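# Exact KPZ relations for capacity and Hausdorff measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** The almost sure KPZ relations of Gwynne–Holden–Miller and Gwynne–Pfeffer convert a Euclidean Hausdorff dimension $d$ into a quantum dimension $q$. We determine what happens at these exponents. An independent Borel set has positive $d$-dimensional Riesz capacity if and only if its quantum counterpart has positive $q$-dimensional capacity. The Hausdorff gauge $r^d$ becomes $t^q(\log\log 1/t)^{1-q}$ for time sets of space-filling SLE, and $t^q\log\log 1/t$ for the Liouville quantum gravity (LQG) metric. Both gauges are exact for Ahlfors regular sets. In particular, for every $\gamma\in(0,2)$, the LQG area measure is a Hausdorff measure of the LQG metric. For sets that depend on the SLE curve, the capacity relation holds up to explicit logarithmic factors, and some loss is unavoidable.

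## 1. Introduction

Fix $\gamma\in(0,2)$ and put $Q=2/\gamma+\gamma/2$. Let $h$ be a whole-plane Gaussian free field (GFF) with average zero on the unit circle, or a $\gamma$-quantum cone in the circle average embedding. Let $\mu_h$ be its area measure, $D_h$ its metric [GM], and $d_\gamma$ the dimension of this metric.

We treat two models together. Each consists of a metric space $(T,\rho)$, a continuous surjection $\pi:T\to\mathbb C$, and a constant $\lambda$.

* **(C) Curve.** Here $\pi=\eta$ is a whole-plane space-filling SLE$_{\kappa'}$, for any $\kappa'>4$, sampled independently of $h$ and then parametrized by $\mu_h$. The space $T$ is its time axis, and $\lambda=\gamma$.
* **(M) Metric.** Here $(T,\rho)=(\mathbb C,D_h)$, the map $\pi$ is the identity, and $\lambda=\gamma/d_\gamma$.

A *lift* of a Borel set $X\subset\mathbb C$ is a Borel set $\widehat X\subset T$ with $\pi(\widehat X)=X$. Throughout, we fix
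$$0<q\le\gamma/\lambda,\qquad \alpha=\lambda q,\qquad d=\alpha Q-\alpha^2/2\in(0,2].$$
In (C) this is the KPZ relation $d=(2+\gamma^2/2)q-\gamma^2q^2/2$.

### Previous results

The first rigorous KPZ relations are due to Benjamini–Schramm [BS], Duplantier–Sheffield [DS] and Rhodes–Vargas [RV11].

Gwynne, Holden and Miller [GHM, Theorem 1.1] treated (C) for the quantum cone with $\kappa'=16/\gamma^2$. They proved that if $X$ is independent of $h$ and has dimension $d$, then almost surely every lift has dimension $q$. Gwynne and Pfeffer [GP] proved the same in (M), together with optimal dimension bounds for sets that depend on $h$. These theorems do not decide whether the capacity or Hausdorff measure at the exponent $q$ is positive.

Finer results concern the full space in (M). Le Gall [LG] proved that the volume measure of the Brownian sphere, which corresponds to $\gamma=\sqrt{8/3}$, is a multiple of the Hausdorff measure with gauge $t^4\log\log(1/t)$. For general $\gamma$, metric balls have volume $t^{d_\gamma+o(1)}$ [AFS], and $\mu_h$ is a Minkowski content measure [GS].

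### New results

For $s>0$ and $b\in\mathbb R$, let
$$k_{s,b}(t)=t^{-s}\bigl(1+\log^+(1/t)\bigr)^b .$$
Write $\operatorname{Cap}_{s,b}(A)>0$ if $A$ carries a probability measure of finite energy for this kernel. The case $b=0$ is Riesz capacity.

We say that $X$ is *independent of the model* if it is independent of $(h,\eta)$ in (C), or of $h$ in (M).

**Theorem 1 (capacity).** Let $X$ be a Borel set independent of the model, and fix $b\in\mathbb R$. Almost surely, for every lift $\widehat X$,
$$\operatorname{Cap}_{q,b}(\widehat X)>0\iff\operatorname{Cap}_{d,b}(X)>0 .$$

**Theorem 2 (Hausdorff measure).** Let $X$ be a Borel set independent of the model. For small $t$, put
$$\phi(t)=t^q\bigl(\log\log(1/t)\bigr)^{\vartheta},\qquad \vartheta=1-q\ \text{ in (C)},\qquad\vartheta=1\ \text{ in (M)}.$$
Almost surely, the following hold for every lift $\widehat X$.

(a) If $\mathcal H^d(X)=0$, then $\mathcal H^q(\widehat X)=0$.

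(b) If $\mathcal H^d(X)>0$, then $\mathcal H^\phi(\widehat X)>0$.

(c) If $X$ is compact and Ahlfors $d$-regular, with $0\notin X$ in the case of the cone, then $0<\mathcal H^\phi(\widehat X)<\infty$.

Ahlfors regularity means that $X$ carries a nonzero measure $\sigma$ with $\sigma(B(x,r))\asymp r^d$ for $x\in X$ and $r\le1$. By (c), the gauge in (b) is optimal.

**Corollary 3.** For every $\gamma\in(0,2)$, almost surely $\mu_h$ is a deterministic positive multiple of the Hausdorff measure of $D_h$ with gauge $t^{d_\gamma}\log\log(1/t)$.

The last theorem has the same independence hypothesis as [GHM], so $X$ may depend on $\eta$.

**Theorem 4.** Consider model (C).

(a) Let $X$ be a Borel set independent of $h$, and fix $b\in\mathbb R$. Almost surely, for every lift $\widehat X$,
$$\operatorname{Cap}_{d,\,b+q\gamma(Q+2)}(X)>0\ \Longrightarrow\ \operatorname{Cap}_{q,b}(\widehat X)>0\ \Longrightarrow\ \operatorname{Cap}_{d,\,b-2(1-q)}(X)>0 .$$

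(b) If $d<1$, there are a compact set $X$, determined by the unparametrized curve, and a lift $\widehat X$ such that almost surely $\operatorname{Cap}_{d,0}(X)>0$ and $\mathcal H^q(\widehat X)=0$.

Part (a) for rational $q$, with Frostman's theorem, recovers [GHM, Theorem 1.1]. Part (b) shows that independence from $\eta$ cannot be dropped from Theorem 1. We do not claim that the logarithmic exponents in (a) are optimal.

### Method

Theorem 1 is an analogue of the classical capacity theorems for Brownian images [Kah]. One direction uses the two-point chaos computation of [BS, RV11], and the converse uses an averaging argument. The main new estimate is the $(n+1)$-point energy bound in Proposition 10. The covering by good and bad balls in Section 6 follows the scheme of Taylor and Wendel [TW], whose gauge for stable subordinators is our gauge in (C).

## 2. Preliminaries

Constants $c,C$ are deterministic and may depend on fixed parameters. They never depend on the number, positions or sizes of the discs considered. We write $C_\omega$ for a finite random constant.

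An open disc $B$ has centre $z_B$ and radius $r_B$, and $aB$ is the concentric disc of radius $ar_B$. The average of $f$ on $\partial B$ is $f_B$, and $h_r(z)=h_{B(z,r)}$. The unit disc is $\mathbb D$.

A *path* means a segment of $\eta$ in (C), with length equal to its duration. In (M) it means any continuous path, with its $D_h$-length. In both models, adding a continuous function $f$ to $h$ multiplies the length element by $e^{\lambda f}$.

### Reductions

A random Borel set is a section $\{z:(\xi,z)\in\mathbf X\}$ of a fixed Borel set, where $\xi$ is a random element of a Polish space. Independence refers to $\xi$. By Fubini's theorem, we may take $X$ deterministic in Theorems 1 and 2.

Using extra independent randomness, the cone field can be written as a GFF plus a function continuous on $\mathbb C\setminus\{0\}$ [GHM, Lemma 3.10]. Adding this function changes $T$ by a locally bi-Lipschitz map away from the single preimage of $0$. We may therefore take $h$ to be the GFF, whose covariance on $\mathbb D$ is $-\log|x-y|$.

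The GFF modulo constants and the unparametrized curve are invariant in law under translations and dilations. Using countable decompositions, or a single rescaling for Theorem 2(c), we assume
$$X\subset v_0:=[0,2^{-10})^2 .$$

### Local quantities

For a disc $B$ and $\delta\in(0,1/2]$, make the following definitions.

* $m(B)=r_B^{\lambda Q}e^{\lambda h_B}$.
* $\ell_\delta(B)$ is the infimum of the lengths of paths in $B$ with Euclidean diameter greater than $\delta r_B$. Put $\ell=\ell_{1/100}$ and $Z_\delta(B)=\log^+\bigl(m(B)/\ell_\delta(B)\bigr)$.
* $S(B)=\mu_h(B)$ in (C). In (M), $S(B)$ is the diameter of $\frac12B$ in the internal metric of $B$. In both cases $\ell_\delta(B)\le S(B)$.
* In (C), $N(B)$ is the number of components of $\eta^{-1}(B)$ that meet $\eta^{-1}(\frac12B)$. In (M), $N(B)=1$.

Thus $\pi^{-1}(\frac12B)$ is covered by $N(B)$ sets of diameter at most $S(B)$.

We use the following known facts.

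**(F1) Scaling.** The field $h(z_B+r_B\,\cdot)-h_B$ has the law of $h$. If $B\subset\mathbb D$, its restriction to $\mathbb D$ is independent of $h_B$, which has variance $\log(1/r_B)$. By the coordinate change rules [DS, GM], the ratios $S(B)/m(B)$ and $\ell_\delta(B)/m(B)$ have laws that do not depend on $B$. For $B\subset\mathbb D$ they are independent of $m(B)$, and
$$\mathbb E\,m(B)^p=r_B^{\zeta(p)},\qquad\zeta(p)=\lambda Qp-\lambda^2p^2/2 .$$
Note that $\zeta(q)=d$, and that $\zeta(p)>2$ for $\gamma/\lambda<p<4/(\gamma\lambda)$.

**(F2) Moments.** We have $\mathbb E\,S(\mathbb D)^p<\infty$ for all real $p<4/(\gamma\lambda)$ ([RV14, Theorems 2.11 and 2.12], [DFGPS, Proposition 3.9]). The $D_h$-distance across a fixed annulus has all negative moments [DFGPS, Proposition 3.1].

**(F3) SLE fills discs.** Outside an event of probability $O(\varepsilon)$, every segment of $\eta$ in $\mathbb D$ of diameter at least $\varepsilon^{1/2}$ contains a disc of radius $\varepsilon$ [GHM, Proposition 3.4 and Remark 3.9]. A fixed point $z$ is almost surely visited once. The segment from that visit until the next exit from $B(z,r)$ contains a disc of radius $r/w$, except with probability $Ce^{-cw}$ [GHM, Lemma 3.6].

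**(F4) Locality.** The area measure and the internal metric in an open set are determined by $h$ in that set. The curve $\eta$ is constructed from an independent whole-plane GFF $\widehat h$, defined modulo integer multiples of a fixed constant. Its segments in $B$ are determined by $\widehat h|_{2B}$ [GMS, Lemma 2.4].

In (C), let $W_\delta(B)$ be the infimum of those $w\ge1$ for which every segment in $B$ of diameter greater than $\delta r_B$ contains a disc of radius $r_B/w$. Put $W=W_{1/100}$. Disjoint time intervals have images that overlap in zero area, so $N(B)\le W(B)^2$.

Also let $u(B,w)$ be the infimum of $\mu_h(B')$ over discs $B'\subset B$ of radius $r_B/w$. Then $\ell_\delta(B)\ge u(B,w)$ whenever $w>W_\delta(B)$.

**Lemma 5.** In (C), for $w\ge1$,
$$\mathbb P(W_\delta(B)>w)\le Ce^{-cw},\qquad \mathbb E\bigl(m(B)/u(B,w)\bigr)^q\le Cw^{q\gamma(Q+2)} .$$
In both models, $\mathbb E\,e^{pZ_\delta(B)}<\infty$ for all $p>0$.

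*Proof.* Take $B=\mathbb D$ and $\varepsilon$ small. Outside an event of probability $O(\varepsilon)$, every segment of diameter greater than $\delta$ visits a point $z\in\varepsilon\mathbb Z^2$ within its initial piece of diameter $\varepsilon^{1/2}$. It then leaves $B(z,\delta/4)$. By (F3),
$$\mathbb P(W_\delta>w)\le C\varepsilon+C\varepsilon^{-2}e^{-cw}.$$
Choose $\varepsilon=e^{-cw/3}$ to obtain the first bound.

Every disc of radius $1/w$ in $\mathbb D$ contains one of $O(w^2)$ fixed discs of radius $1/(2w)$. So (F1) and (F2) give
$$\mathbb E\,u(\mathbb D,w)^{-p}\le C_pw^{2-\zeta(-p)} .$$
For $p=2/\gamma\ge q$, the exponent is $2(Q+2)$. Jensen's inequality gives the second bound.

Taking $w=W_\delta+1$, which is independent of $h$, gives the last claim in (C). In (M), a path in $\mathbb D$ of diameter greater than $\delta$ crosses one of finitely many fixed annuli, so (F2) applies. ∎

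### Dyadic squares

The letter $v$ denotes a half-open dyadic subsquare of $v_0$, of side $r_v=2^{-n_v}$. Let $B_v$ be the concentric disc of radius $2r_v$, so that $v\subset\frac12B_v$. By (F1), (F2), Lemma 5 and Borel–Cantelli, there is a constant $K$ such that almost surely
$$r_v^K\le\ell(B_v)\le S(B_v)\le r_v^{1/K}\quad\text{for all but finitely many }v. \tag{1}$$

Write $v\sim v'$ if the two squares have equal size and disjoint closures, while the closures of their parents meet. The products $v\times v'$ with $v\sim v'$ partition $v_0^2$ minus the diagonal. On such a product, $r_v\le|x-y|\le6r_v$. Each $v$ has boundedly many partners.

### An auxiliary chaos

Let $\sigma\ne0$ be a measure with compact support in $B(0,1/10)$. Suppose that $\sigma(B(x,r))\le Ar^{d'}$ for all $x,r$, where $d'>\alpha^2/2$. The choice $d'=d$ is allowed, because $d-\alpha^2/2=\alpha(Q-\alpha)>0$.

By [Ber], the measures
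$$\nu_\varepsilon=\varepsilon^{\alpha^2/2}e^{\alpha h_\varepsilon}\sigma$$
converge weakly in probability to a measure $\nu$ with mean $\sigma$. For each Borel set $V$, $\nu_\varepsilon(V)\to\nu(V)$ in $L^1$. Adding a continuous $f$ to $h$ multiplies $\nu$ by $e^{\alpha f}$. Hence $\{\nu=0\}$ is a tail event for a smooth series expansion of $h$, and $\nu\ne0$ almost surely.

**Lemma 6.** There are $s,c,C>0$, depending only on $A,d',\alpha$, such that
$$\mathbb E\,\nu(V)^{1+s}\le C\sigma(V)(\operatorname{diam}V)^c$$
for Borel sets $V\subset B(0,1/10)$. Almost surely, $\sup_x\nu(B(x,r))\le r^{c'}$ for all small $r$, with a deterministic $c'>0$.

*Proof.* Fatou's lemma and the Cameron–Martin formula give
$$\mathbb E\,\nu(V)^{1+s}\le\int_V\mathbb E\Bigl(\int_V|x-y|^{-\alpha^2}\nu(dy)\Bigr)^s\sigma(dx).$$
For $s<1$, (F1) and Jensen's inequality give
$$\mathbb E\,\nu(B(x,r))^s\le Cr^{s(d'+\alpha^2/2)-s^2\alpha^2/2}.$$
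Split the inner integral into dyadic annuli around $x$. The annulus of radius $r$ contributes at most $Cr^{s(d'-\alpha^2/2-s\alpha^2/2)}$, and this exponent is positive for small $s$. This proves the first claim. For the second, sum over the squares of each dyadic generation and apply Borel–Cantelli. ∎

Finally, suppose $\nu$ is carried by $X$. Then every lift $\widehat X$ carries a measure $\widehat\nu$ with $\pi_*\widehat\nu=\nu$. Indeed, the Jankov–von Neumann selection theorem gives a universally measurable section $X\to\widehat X$.

## 3. Proofs of Theorems 1, 2(a) and 4(a)

Choose a constant $A_0$ so large that, by Lemma 5, almost surely in (C),
$$W(B_v)<A_0n_v\quad\text{for all but finitely many }v. \tag{2}$$
We first take $X$ deterministic.

### From Euclidean to quantum capacity

For Theorem 1, put $Y_v=\ell(B_v)$ and $b_0=0$. For Theorem 4(a), put $Y_v=u(B_v,A_0n_v)$ and $b_0=q\gamma(Q+2)$. In both cases, (F1) and Lemma 5 give
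$$\mathbb E\,Y_v^{-q}\le Cn_v^{b_0}r_v^{-\alpha Q-\alpha^2/2}.$$
After increasing $K$, almost surely $r_v^K\le Y_v\le\ell(B_v)\le r_v^{1/K}$ for all but finitely many $v$.

Suppose that $X$ carries a nonzero measure $\sigma$ of finite $k_{d,b+b_0}$-energy. Fix $d'\in(\alpha^2/2,d)$. Restrict $\sigma$ to a compact subset of $X$ of positive mass on which its $d'$-potential is bounded. Then $\sigma(B(x,r))\le Cr^{d'}$, so the chaos $\nu$ is nonzero and has no atoms.

Let $v\sim v'$, $x\in v$ and $y\in v'$. For small $\varepsilon$, the weight $\varepsilon^{\alpha^2}e^{\alpha h_\varepsilon(x)+\alpha h_\varepsilon(y)}$ has mean at most $r_v^{-\alpha^2}$. Weighting by it shifts $h$ by a function that is at least $2\alpha\log(1/r_v)-C$ on $B_v$. This multiplies $Y_v^{-q}$ by at most $Cr_v^{2\alpha^2}$. By Fatou's lemma,
$$\mathbb E\bigl[\nu(v)\nu(v')Y_v^{-q}\bigr]\le Cn_v^{b_0}r_v^{-d}\sigma(v)\sigma(v').$$
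Therefore, almost surely,
$$\sum_{v\sim v'}n_v^bY_v^{-q}\nu(v)\nu(v')<\infty. \tag{3}$$

If $\pi(s)\in v$ and $\pi(t)\in v'$, then $\rho(s,t)\ge\ell(B_v)>0$. Hence $k_{q,b}(\rho(s,t))\le C_\omega n_v^bY_v^{-q}$. By (3), every lifted measure $\widehat\nu$ has finite energy.

### From quantum to Euclidean capacity

Choose $p\in(\gamma/\lambda,4/(\gamma\lambda))$ and $a\in(0,d/q)$ with $2+ap<\zeta(p)$. Define
$$M'_v=\sup_{v'\subset v}(r_v/r_{v'})^aS(B_{v'}),\qquad M_v=\max\bigl(M'_v,r_v^{d/q}\bigr).$$
The ratio $M'_v/m(B_v)$ is independent of $m(B_v)$. Its $p$-th moment is at most $C\sum_{j\ge0}2^{j(2+ap-\zeta(p))}<\infty$. Thus
$$\mathbb E\,M_v^q\le Cr_v^d,\qquad M_{v'}\le2^{-a}M_v\ \text{ for each child }v'\text{ of }v. \tag{4}$$
In particular, $1+\log^+(1/M_v)\asymp n_v$, with random constants.

Let $\widehat\omega$ be any probability measure on $\pi^{-1}(X)$ of finite $k_{q,b}$-energy, and put $\omega=\pi_*\widehat\omega$. Partition $\pi^{-1}(v)$ into at most $N(B_v)$ sets of diameter at most $M_v$. By Cauchy–Schwarz,
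$$\omega(v)^2\le N(B_v)\;\widehat\omega^{\otimes2}\{(s,t):\pi(s)\in v,\ \rho(s,t)\le M_v\}.$$

We have $k_{q,b}(y)\le C(x/y)^{q/2}k_{q,b}(x)$ for $x\le y$. So the geometric decay in (4) gives
$$\sum_{v\ni\pi(s),\ M_v\ge\rho(s,t)}k_{q,b}(M_v)\le Ck_{q,b}(\rho(s,t)).$$
Combining the last two displays yields
$$\sum_v\frac{\omega(v)^2}{U_v}<\infty,\qquad\text{where }U_v=N(B_v)M_v^qn_v^{-b}. \tag{5}$$
Since $N(B_v)$ is independent of $h$, we have $\mathbb E\,U_v\le Cr_v^dn_v^{-b'}$ with $b'=b$.

For Theorem 4(a), modify this as follows. By (2), $\eta^{-1}(v)$ is covered by $C_\omega n_v^2$ intervals of total length at most $M_v$. Cut them into $C_\omega n_v^2$ intervals of length at most $M_v/n_v^2$. These lengths still decay geometrically. The same argument gives (5) with
$$U_v=M_v^qn_v^{-b'},\qquad b'=b-2(1-q).$$

Suppose now that, with positive probability, some probability measure on $X$ satisfies (5). Then there are a constant $C_0$ and an event $F$ of positive probability on which some such measure makes the sum at most $C_0$. Choose $\omega$ measurably on $F$, by the Jankov–von Neumann theorem, and set $\sigma=\mathbb E[\omega;F]$. This is a nonzero measure on $X$. By Cauchy–Schwarz,
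$$\sigma(v)^2\le\mathbb E[U_v]\;\mathbb E\bigl[\omega(v)^2/U_v;F\bigr].$$
It follows that $\sum_vr_v^{-d}n_v^{b'}\sigma(v)^2<\infty$. Hence $\sigma$ has no atoms. Since $2\sigma(v)\sigma(v')\le\sigma(v)^2+\sigma(v')^2$, it also has finite $k_{d,b'}$-energy. This completes the proof of Theorem 1.

In the versions used for Theorem 4(a), the weights $Y_v$ and $U_v$ depend only on $h$. So the existence of measures on $X$ satisfying (3) or (5) is a property of $(X,h)$ alone. The curve enters only through almost sure bounds that do not involve $X$. Fubini's theorem therefore proves Theorem 4(a) whenever $X$ is independent of $h$. ∎

*Proof of Theorem 2(a).* Cover $X$ by small discs $\frac12B_i$. The $q$-dimensional Hausdorff content of $\pi^{-1}(X)$ is at most $\sum_iN(B_i)S(B_i)^q$. This has mean at most $C\sum_ir_{B_i}^d$, which can be made arbitrarily small. ∎

## 4. Crossing many discs

Call a finite family of discs, with repetitions allowed, *sparse* if it has the following property for every $s>0$. Each set of diameter less than $s$ contains the centres of at most five members of radius at least $s$.

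A sparse family of $n$ discs satisfies
$$\sum_{B,B':\ 2B\cap2B'\ne\emptyset,\ r_{B'}\le r_B}\frac{r_{B'}}{r_B}\le Cn. \tag{6}$$
Indeed, for fixed $B'$, boundedly many discs $B$ occur at each dyadic scale.

Part (a) of the next lemma is a form of the well-separated pair bound [CK].

**Lemma 7.**

(a) Let $P\subset\mathbb C$ be finite. There are numbers $s(p)>0$, $p\in P$, such that for any distinct $x,y\in P$, some $p\in P$ satisfies
$$|x-y|/3\le s(p)\le2|x-y|,\qquad|p-x|\le2|x-y|.$$

(b) Let $\mathcal F$ be a sparse family of $n$ discs, and let $a\in(0,1)$. For each $B\in\mathcal F$, take two discs of radius $ar_B$ whose centres lie in $B$ and are at least $7ar_B$ apart. Then $c(a)n$ of these discs are pairwise disjoint.

*Proof.* (a) Order $P$ so that each point is as far as possible from the set of earlier points. Let $s(p)$ be that distance, with $s=\operatorname{diam}P+1$ for the first point. These numbers are nonincreasing.

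Put $s=|x-y|/3$. Every point of $P$ is within distance $s$ of $\{p:s(p)\ge s\}$. The points found in this way for $x$ and $y$ are distinct and at most $5s$ apart. The later one has the required properties.

(b) Examine the $2n$ discs in order of increasing radius, and keep each one that is disjoint from those already kept. Let $P$ be the set of centres of the kept discs.

Each of the two centres attached to $B$ is within $2ar_B$ of $P$. By (a), some $p\in P$ has $s(p)\asymp r_B$ and $|p-z_B|\le Cr_B$. By sparseness, each $p$ arises from boundedly many $B$. Hence $|P|\ge cn$. ∎

**Lemma 8.** Put $Z=Z_{1/2}$ and $p(s)=\mathbb P(Z(\mathbb D)>s)$. If $4B_1,\dots,4B_n$ are disjoint, then
$$\mathbb P\bigl(Z(B_i)>s\text{ for all }i\bigr)\le\bigl(Cp(s)^c\bigr)^n .$$

*Proof.* Let $\mathbf h=h$ in (M) and $\mathbf h=(h,\widehat h)$ in (C). Fix the additive constants on a circle surrounding all the discs. By (F4), the $i$-th event depends only on $\mathbf h|_{2B_i}$. It is unchanged by adding any constant to $h$, or an allowed constant to $\widehat h$.

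By the Markov property, $\mathbf h=\mathbf g+\sum_i\mathbf h_i$, with independent summands. Here $\mathbf h_i$ is a zero-boundary field on $4B_i$, and $\mathbf g$ is harmonic in each $4B_i$. Let $O_i$ be the Dirichlet energy of $\mathbf g$ in $3B_i$, normalized as in the Cameron–Martin norm. By scaling, $\mathbb E\,O_i$ is a finite constant.

Given $\mathbf g$, the events are independent. Let $p_i$ be their conditional probabilities, and let $p_i^0$ be the value when $\mathbf g=0$. Subtract an allowed constant, multiply by a cutoff, and use Poincaré's inequality. This extends $\mathbf g|_{2B_i}$ to a zero-boundary function on $4B_i$ of energy at most $C(1+O_i)$. Cameron–Martin and Cauchy–Schwarz give
$$p_i^2\le e^{C(1+O_i)}p_i^0,\qquad(p_i^0)^2\le e^{C(1+O_i)}p_i .$$
Averaging the second inequality over $\{O_i\le2\mathbb EO_i\}$ gives $(p_i^0)^2\le Cp(s)$. Since $p_i\le1$, a small power of the first inequality then gives
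$$p_i\le Ce^{O_i/4}p(s)^c .$$

Harmonic extension decreases energy, and the discs are disjoint. So the quadratic form $\sum_iO_i$ is bounded by the squared Cameron–Martin norm. It therefore equals $\sum_ka_k\xi_k^2$, where the $\xi_k$ are independent standard Gaussians, $0\le a_k\le1$, and $\sum_ka_k\le Cn$. Hence
$$\mathbb E\,e^{\sum_iO_i/4}=\prod_k(1-a_k/2)^{-1/2}\le C^n .$$
Taking the expectation of $\prod_ip_i$ proves the lemma. ∎

The next lemma allows the discs to overlap and to be nested.

**Lemma 9.** Fix $p>0$ and $\delta\in(0,1/2]$. Every sparse family $\mathcal F$ of $n$ discs satisfies
$$\mathbb E\exp\Bigl(p\sum_{B\in\mathcal F}Z_\delta(B)\Bigr)\le C^n .$$

*Proof. Step 1: smaller discs.* For $a\le\delta/60$, fix a family $\mathcal G(B)$ of $O(a^{-2})$ discs of radius $ar_B$ with centres in $B$. Choose it so that every point of $B$ is within $ar_B/4$ of a centre. Put
$$G(B)=\max_{B'\in\mathcal G(B)}\log^+\bigl(m(B)/m(B')\bigr).$$

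A path in $B$ of diameter greater than $\delta r_B$ contains at least $\delta/(30a)$ points that are pairwise at least $30ar_B$ apart. In the disc $B'$ corresponding to each point, it has a subpath of diameter greater than $r_{B'}/2$. Consequently, for $s\ge0$:

> $(*)$ If $Z_\delta(B)>G(B)+s$, then $Z(B')>s$ for at least $\delta/(30a)$ discs $B'\in\mathcal G(B)$ whose centres are pairwise at least $28ar_B$ apart.

*Step 2: a better tail for one disc.* Take $\delta=1/2$ and $a=1/s$, with $s$ large. Then $G(B)$ is the positive part of a maximum of $O(s^2)$ Gaussians, each with mean and variance $O(\log s)$. Lemma 5 gives $p(s)\le Ce^{-s}$. By $(*)$ and Lemma 8,
$$p(2s)\le Cs^2e^{-cs^2/\log s}+(Cs^2e^{-cs})^{s/60}.$$
In particular, $p(s)\le Ce^{-s^{3/2}}$.

*Step 3: the sum of the excesses.* Return to the given $\delta$, and fix $a=\delta/60$. Let $n_s$ be the number of $B\in\mathcal F$ with $Z_\delta(B)>G(B)+s$.

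If $n_s\ge k$, choose $k$ such discs, and for each choose two discs supplied by $(*)$. There are at most $\binom nkC^k$ choices. By Lemma 7(b), $ck$ of the chosen small discs have disjoint quadruples. So Lemma 8 gives
$$\mathbb P(n_s\ge k)\le\binom nk\bigl(Ce^{-cs^{3/2}}\bigr)^k,\qquad\text{and hence}\qquad\mathbb E\,e^{tn_s}\le\bigl(1+Ce^{t-cs^{3/2}}\bigr)^n .$$
Now $\sum_B(Z_\delta(B)-G(B))^+\le n+\sum_{s\ge1}n_s$. Hölder's inequality, with exponents proportional to $s^{5/4}$, gives $\mathbb E\exp(2p\sum_sn_s)\le C^n$.

*Step 4: the Gaussian terms.* For $B'\in\mathcal G(B)$ and smooth $f$, the trace and Poincaré inequalities give
$$|f_B-f_{B'}|\le Cr_B^{-1}\int_{2B}|\nabla f| .$$
By duality and (6), for any subfamily of $\mathcal F$ and any choices of $B'$,
$$\operatorname{Var}\sum_B(h_B-h_{B'})\le C\Bigl\|\sum_Br_B^{-1}\mathbf 1_{2B}\Bigr\|_{L^2}^2\le Cn .$$
Bound $e^{2pG(B)}$ by $1+\sum_{B'}(m(B)/m(B'))^{2p}$, and expand the product over $B$. There are at most $C^n$ terms, each of mean at most $C^n$. Hence $\mathbb E\exp(2p\sum_BG(B))\le C^n$. Cauchy–Schwarz and Step 3 finish the proof. ∎

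## 5. Proof of Theorem 2(b)

By Frostman's lemma, a compact subset of $X$ carries a probability measure $\sigma$ with $\sigma(B(x,r))\le Cr^d$. Let $\nu$ be its chaos. For $\mathbf x=(x_0,\dots,x_n)$, put
$$\Delta(\mathbf x)=\inf\bigl\{\operatorname{diam}_\rho\{t_0,\dots,t_n\}:\pi(t_i)=x_i\text{ for all }i\bigr\}.$$
For $R\le2^{-9}$, let $\Omega_R$ be the set of tuples of distinct points of $v_0$ whose Euclidean diameter lies in $(R/4,R)$.

**Proposition 10.** Uniformly in $R$ and $n\ge1$,
$$\mathbb E\int_{\Omega_R}\Delta^{-qn}\,d\nu^{\otimes(n+1)}\le(Cn^\vartheta)^n .$$

*Proof.* Fix $\mathbf x\in\Omega_R$. For $1\le j\le n$, let $r_j\le R_j$ be the two smallest distances from $x_j$ to $x_0,\dots,x_{j-1}$, with the convention $R_1=R$. Let $\mathcal F$ consist of the $2n$ discs $B(x_j,r_j)$ and $B(x_j,R_j)$.

If three of the points lie in a set of diameter less than $s$, the last of them has $R_j<s$. So $\mathcal F$ is sparse, and it remains sparse after adding $B(x_0,1)$.

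Fix $0<\tau<\min(\alpha,Q-\alpha)$. Give $B(x_j,r_j)$ the exponent $p_B=(\alpha-\tau)/\lambda$, and give $B(x_j,R_j)$ the exponent $p_B=\tau/\lambda$. The exponents sum to $qn$.

*Step 1: a deterministic bound.* We claim that
$$\Delta(\mathbf x)^{-qn}\le C^nn^{(\vartheta-1)n}\,\Phi(\mathbf x),\qquad\Phi(\mathbf x):=\prod_{B\in\mathcal F}\ell(B)^{-p_B}. \tag{7}$$
For each $B\in\mathcal F$, some $x_i$ is at distance greater than $r_B/8$ from $z_B$. So $\Delta\ge\ell(B)$, which proves (7) in (M).

In (C), let $I$ be a time interval whose image contains all the $x_i$. For each $B$, take two discs of radius $r_B/56$. Centre one at $z_B$, and the other at a point of $\eta(I)$ at distance $r_B/8$ from $z_B$. During $I$, the curve spends time at least $\ell(B)$ in each of them.

Apply Lemma 7(b) to the $i$ discs with the largest values of $\ell(B)$. It shows that the $i$-th largest value is at most $C|I|/i$. Since $p_B\le q$,
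$$\prod_B\ell(B)^{p_B}\le\Bigl(\frac{C|I|}{2n}\Bigr)^{qn}\prod_{i=1}^{2n}\Bigl(\frac{2n}{i}\Bigr)^q\le C^n\Bigl(\frac{|I|}{n}\Bigr)^{qn}.$$
This proves (7) in (C).

*Step 2: the Gaussian computation.* Put $2\beta=\tau(Q-\alpha-\tau/2)>0$. We claim that
$$\mathbb E\int_{\Omega_R}\Phi\,d\nu^{\otimes(n+1)}\le C^n\int_{\Omega_R}\prod_{j=1}^nr_j^{-d}(r_j/R_j)^{2\beta}\,d\sigma^{\otimes(n+1)}. \tag{8}$$

A path admissible for $\ell(B)$ remains admissible for nearby discs. So $\Phi$ is lower semicontinuous. By weak convergence, Fatou's lemma and monotone convergence, it suffices to prove the bound for $\nu_\varepsilon$ as $\varepsilon\to0$, on tuples whose points are more than a fixed $\varepsilon_0>0$ apart.

Define $\Gamma=\sum_{j=0}^n\Gamma_j$, where $\Gamma_0=\alpha h_\varepsilon(x_0)$ and, for $j\ge1$,
$$\Gamma_j=\alpha h_\varepsilon(x_j)-(\alpha-\tau)h_{r_j}(x_j)-\tau h_{R_j}(x_j).$$
The quantity to integrate against $\sigma^{\otimes(n+1)}$ is
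$$\prod_{j=1}^nr_j^{-\alpha Q}(r_j/R_j)^{\tau Q}\cdot\varepsilon^{(n+1)\alpha^2/2}\,\mathbb E\Bigl[e^\Gamma\prod_B\bigl(m(B)/\ell(B)\bigr)^{p_B}\Bigr]. \tag{9}$$

For a disc $B$, write $g^B(z)=\log^+\bigl(r_B/(|z-z_B|\vee\varepsilon)\bigr)$. For $j\ge1$, the covariance of $\Gamma_j$ with $h$ is the nonnegative function
$$f_j=(\alpha-\tau)g^{B(x_j,r_j)}+\tau g^{B(x_j,R_j)},$$
and
$$\operatorname{Var}\Gamma_j=\alpha^2\log(r_j/\varepsilon)+\tau^2\log(R_j/r_j).$$
At most one earlier point lies in $B(x_j,R_j)$. Dropping the negative terms of each $\Gamma_i$ therefore gives
$$\sum_{i<j}\operatorname{Cov}(\Gamma_i,\Gamma_j)\le\alpha\sum_{i<j}f_j(x_i)+o(1)=\alpha\tau\log(R_j/r_j)+o(1).$$
The errors are uniform on the tuples considered. Thus
$$\varepsilon^{(n+1)\alpha^2/2}\,\mathbb E\,e^\Gamma\le(1+o(1))\prod_jr_j^{\alpha^2/2}(R_j/r_j)^{\tau^2/2+\alpha\tau}. \tag{10}$$

On the discs of $\mathcal F$, weighting by $e^\Gamma$ shifts $h$ by $F=\alpha g^{B(x_0,1)}+\sum_jf_j$. This multiplies $m(B)/\ell(B)$ by at most $\exp(\lambda(F_B-\inf_BF))$. We check that
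$$\sum_{B\in\mathcal F}\bigl(F_B-\inf_BF\bigr)\le Cn. \tag{11}$$
It suffices to sum $(g^{B'})_B-\inf_Bg^{B'}$ over pairs $B,B'$ in $\mathcal F\cup\{B(x_0,1)\}$. The term vanishes when the discs are disjoint. For intersecting pairs there are two cases.

* If $r_{B'}\le r_B$, the term is at most $(g^{B'})_B\le Cr_{B'}/r_B$. These terms sum to at most $Cn$, by (6).
* If $r_{B'}>r_B$, the term is at most $C\min(1,r_B/|z_B-z_{B'}|)$. Fix $B$ and $s\ge2r_B$. The discs with $s\le|z_B-z_{B'}|<2s$ have radius at least $s/2$, so there are boundedly many. There are also boundedly many with $|z_B-z_{B'}|<2r_B$. The sum over $B'$ is therefore bounded.

This proves (11). By Lemma 9, the expectation in (9) is at most $C^n\,\mathbb E\,e^\Gamma$. Together with (10), this gives (8).

*Step 3: integration.* Put $\Lambda_j=\sum_{1\le i\le j}\log(R_i/r_i)$. We claim that, for fixed $x_0,\dots,x_{j-1}$,
$$\int_{\{r_j<R\}}r_j^{-d}(r_j/R_j)^\beta\,\sigma(dx_j)\le C(j+\Lambda_{j-1}). \tag{12}$$
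For $j=1$ this follows directly from $\sigma(B(x,r))\le Cr^d$. For $j\ge2$, put $P=\{x_0,\dots,x_{j-1}\}$ and $P'=P\cap B(x_j,5r_j)$. Split the integral into three parts.

1. *$P'$ is a single point $x_i$.* Let $e_i$ be the distance from $x_i$ to the rest of $P$. Then $r_j=|x_j-x_i|\le e_i/4$ and $R_j\ge e_i/2$. Each $i$ contributes at most
$$Ce_i^{-\beta}\int_{B(x_i,e_i)}|x-x_i|^{\beta-d}\sigma(dx)\le C.$$

2. *$\operatorname{diam}P'\ge r_j$.* Lemma 7(a) gives $p\in P$ with $s(p)\asymp r_j$ and $|x_j-p|\le Cs(p)$. Each $p$ contributes at most $C$.

3. *$|P'|\ge2$ and $\operatorname{diam}P'<r_j$.* Let $l$ be the second smallest index in $P'$. Then $r_l\le r_j\le R_l$ and $r_j\le|x_j-x_l|\le2r_j$. Each $l$ contributes at most
$$C\int_{r_l\le|x-x_l|\le2R_l}|x-x_l|^{-d}\sigma(dx)\le C\bigl(1+\log(R_l/r_l)\bigr).$$

Summing the contributions proves (12).

Now split the integral in (8) according to $\Lambda_n\in[k-1,k)$, for $k\ge1$. On this part, $\prod_j(r_j/R_j)^\beta\le e^{-\beta(k-1)}$, and $\Lambda_j<k$ for every $j$. Integrate $x_n,\dots,x_1$ in turn, using (12). The whole integral is at most
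$$\sum_{k\ge1}e^{-\beta(k-1)}C^n(n+k)^n\le(C'n)^n .$$
With (7) and (8), this proves the proposition. ∎

*Proof of Theorem 2(b).* For a large integer $l$, put $t=2^{-l}$ and $n=\lceil\log l\rceil$. By Lemma 6, there is an integer $K$ such that, almost surely for large $l$, every closed disc of radius $2^{-Kl}$ has $\nu$-mass at most $t^q$. Tuples of Euclidean diameter at most $2^{-Kl}$ then have total mass at most $\nu(\mathbb C)t^{qn}$.

Up to a null set, the other tuples lie in the sets $\Omega_{2^{-k}}$ with $9\le k\le Kl$. Apply Proposition 10, Markov's inequality and Borel–Cantelli. Almost surely, for large $l$,
$$\nu^{\otimes(n+1)}(\Delta\le t)\le\nu(\mathbb C)t^{qn}+l^3(Ct^qn^\vartheta)^n\le(C_1\phi(t))^n,$$
where we used $l^3\le e^{3n}$.

Let $\widehat\nu$ be any lifted measure, and let $B_\rho$ denote balls in $T$. The last bound implies
$$\int\widehat\nu\bigl(B_\rho(y,t/2)\bigr)^n\,\widehat\nu(dy)\le(C_1\phi(t))^n .$$
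So the set of $y$ with $\widehat\nu(B_\rho(y,t/2))>e^2C_1\phi(t)$ has $\widehat\nu$-mass at most $l^{-2}$. By Borel–Cantelli,
$$\limsup_{t\to0}\frac{\widehat\nu(B_\rho(y,t))}{\phi(t)}\le C\qquad\text{for }\widehat\nu\text{-almost every }y.$$
The mass distribution principle gives $\mathcal H^\phi(\widehat X)\ge c\,\nu(\mathbb C)>0$. ∎

## 6. Proofs of Theorem 2(c) and Corollary 3

Positivity in Theorem 2(c) follows from part (b). For finiteness, we prove
$$\mathbb E\,\mathcal H^\phi(\pi^{-1}(X))<\infty. \tag{13}$$

Let $\sigma$ be a regular measure on $X$, and let $\nu$ be its chaos. Write $\|K\|=\mu_h(K)$ in (C), and $\|K\|=\operatorname{diam}_{D_h}K$ in (M). If a connected set $K$ is covered by finitely many discs $\frac12B_i$, then $\|K\|\le\sum_iS(B_i)$.

Fix a large integer $L$ and a point $x\in X$. Put $\varepsilon=2^{-3L^2}$. Let $\widetilde{\mathbb P}$ be the law weighted by $e^{\alpha h_\varepsilon(x)}$. On $\mathbb D$, this adds $\alpha\log\bigl(1/(|\cdot-x|\vee\varepsilon)\bigr)$ to the field.

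We make one trial at each radius $r=4^{-Li}$, $1\le i\le L$. A trial succeeds if $B(x,r)$ has unusually large $\nu$-mass for its quantum size. All constants below are uniform in $x$, $r$, $L$ and the depth $J\ge1$, which is chosen later. Put $n=2^J$.

### One trial

By regularity, there is $a\in(0,1/100)$ with the following property. For $y\in X$ and $s\le1$, some $y'\in X$ satisfies $100as\le|y-y'|<s$.

Put $s_j=a^{j+1}r$. Choose $y_\emptyset\in X$ with $50ar\le|y_\emptyset-x|<r/2$. For each binary word $w$ of length $j<J$, put $y_{w0}=y_w$, and choose $y_{w1}\in X$ with $100as_j\le|y_{w1}-y_w|<s_j$.

Let $V_w=B(y_w,2s_{|w|})$. Then $2V_{w0}$ and $2V_{w1}$ are disjoint subsets of $V_w$, and $2V_\emptyset\subset B(x,r)\setminus B(x,4ar)$.

Add a vertex $*$, of level $|*|=-1$, as the parent of $\emptyset$, and put $V_*=B(x,20r)$. Define the connected sets
$$K_*=\overline{B(x,10r)}\setminus\bigl(V_\emptyset\cup B(x,ar)\bigr),\qquad K_w=\overline{V_w}\setminus(V_{w0}\cup V_{w1}),$$
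with $K_w=\overline{V_w}$ when $|w|=J$. Also define the annuli
$$A_l=\{z:2^{-l-1}ar\le|z-x|\le2^{-l}ar\},\qquad l\ge0.$$

Cover each of these sets by boundedly many discs $\frac12B$ centred in it. Take $r_B=s_{|w|+1}/2$ for $K_w$, including $w=*$, and $r_B=2^{-l-2}ar$ for $A_l$. Let $S(K_w)$ and $S(A_l)$ be the corresponding sums of $S(B)$. Put
$$S_w=S(K_w)\ \ (w\ne*),\qquad S_*=S(K_*)+\sum_{l<L}S(A_l),\qquad\Theta=\max_w2^{J-|w|}S_w,$$
where the maximum includes $w=*$.

Since $\alpha<Q$, (F1) and (F2) give, for a small fixed $p>0$,
$$\widetilde{\mathbb E}\bigl(S(A_l)/m(V_*)\bigr)^p\le C2^{l(\lambda p\alpha-\zeta(p))}\le C2^{-cl}. \tag{14}$$

**Lemma 11.** There are $c_1,C_2>0$ such that the event
$$E_r=\{\nu(V_\emptyset)\ge c_1n\Theta^q\}$$
has $\widetilde{\mathbb P}$-probability at least $e^{-C_2n}$.

*Proof.* We construct a shift of the field, taken from a small finite family, that produces $E_r$.

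Let $S_w^+$ be the maximum of $S_{w'}$ over $w$ and its neighbours in the tree. Writing $w^-$ for the parent of $w$, set
$$g_w=\bigl\lfloor\lambda^{-1}\log(2^{|w|-J}/S_w^+)\bigr\rfloor,\qquad k_w=g_w-g_{w^-}\ \ (w\ne*).$$
Let $\chi_w$ be a rescaled copy of a fixed smooth cutoff with values in $[0,1]$, equal to $1$ on $V_w$ and supported in $2V_w$. Put
$$g=g_*+\sum_{w\ne*}k_w\chi_w .$$
The gradients of the $\chi_w$ have disjoint supports. So the Dirichlet energy of $g$ is at most $C\sum_wk_w^2$.

On the discs defining $S_w$, the function $g$ is at most the maximum of $g_{w'}$ over $w$ and its neighbours. Hence the field $h+g$ has $\Theta\le2$. For each of the $n$ leaves $w$, its chaos satisfies
$$\nu_{h+g}(V_w)=e^{\alpha g_w}\nu(V_w)\ge e^{-\alpha}\nu(V_w)/(S_w^+)^q .$$

The shift defining $\widetilde{\mathbb P}$ has bounded oscillation on $V_*\setminus B(x,ar/2)$. So (F1), (F2) and (14) show that the variables
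$$\log\bigl(S_w/m(V_w)\bigr)\qquad\text{and}\qquad\log\bigl(m(V_w)/m(V_{w^-})\bigr)$$
are bounded in $L^2(\widetilde{\mathbb P})$. In particular, $\widetilde{\mathbb E}\sum_wk_w^2\le Cn$.

For a leaf $w$, rescale $20V_w$ to the unit disc. Regularity, Lemma 6 and the Paley–Zygmund inequality show that $\nu(V_w)\ge c\,m(20V_w)^q$ with probability at least $c$. The ratios $S_w^+/m(20V_w)$ are tight. Thus each leaf has $\nu_{h+g}(V_w)\ge c$ with probability at least $c$.

It follows that a fixed positive fraction of the leaves have this property, with probability bounded below. Choose $c_1$ small and $C_3$ large. Then
$$\widetilde{\mathbb P}\Bigl(h+g\in E_r,\ \sum_wk_w^2\le C_3n\Bigr)\ge c .$$

The event $E_r$ is invariant under adding constants, so $g_*$ can be discarded. There are at most $C^n$ integer vectors $(k_w)$ with $2n-1$ coordinates and $\sum_wk_w^2\le C_3n$. For each corresponding deterministic function $g$, Cameron–Martin and Cauchy–Schwarz give
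$$\widetilde{\mathbb P}(h+g\in E_r)\le C^n\,\widetilde{\mathbb P}(E_r)^{1/2}.$$
A union bound proves the lemma. ∎

Suppose that $E_r$ occurs and that
$$\sum_{l\ge L}S(A_l)\le S_* . \tag{15}$$
In (C), summing over the whole tree gives $\|B(x,10r)\|\le Cn\Theta$. In (M), summing along branches gives $\|B(x,10r)\|\le C\Theta$. In both cases,
$$\nu(B(x,r))\ge c\,n^\vartheta\,\|B(x,10r)\|^q. \tag{16}$$
By (14) and the negative moments in (F2), the $\widetilde{\mathbb P}$-probability that (15) fails is at most $C2^{-cL}$.

### Many trials

Choose the largest $J$ with $e^{-C_2n}\ge L^{-1/2}$. Then $n\asymp\log L$.

The event $E_r$ depends only on the field modulo constants in the annulus
$$\{z:2^{-L-2}ar<|z-x|<11r\}.$$
Consecutive annuli are separated by a factor of at least $c2^L$ in radius.

In logarithmic polar coordinates about $x$, the circle average has independent increments. The $k$-th Fourier modes are independent stationary Ornstein–Uhlenbeck processes of rate $k\ge1$. So linear functionals from two different annuli have correlation at most $C2^{-L}$.

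For jointly Gaussian families, the maximal correlation of arbitrary square-integrable functionals equals that of linear functionals [KR]. Hence the events $E_r$ have pairwise covariances at most $C2^{-L}$. The expected number that occur is at least $\sqrt L$.

Call $x$ *good* if (16) holds for one of the $L$ radii, and *bad* otherwise. Chebyshev's inequality and the bound for (15) give
$$\widetilde{\mathbb P}(x\text{ is bad})\le CL^{-1/2}.$$

Let $B=B(x,\varepsilon)$. By (F1), the weighting does not change the law of $S(B)/m(B)$. By (F2), this ratio has a moment of order greater than $q$. So Hölder's inequality gives
$$\mathbb E\bigl[S(B)^q;\,x\text{ bad}\bigr]=\varepsilon^d\,\widetilde{\mathbb E}\bigl[(S(B)/m(B))^q;\,x\text{ bad}\bigr]\le C\varepsilon^dL^{-c}. \tag{17}$$

### The covering

Choose $O(\varepsilon^{-d})$ points $x\in X$ such that the discs $B(x,\varepsilon/2)$ cover $X$. For each good point, choose a disc $B(x,r)$ satisfying (16). By Vitali's lemma, there is a disjoint subfamily whose fivefold enlargements cover all these discs.

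Form a family $\mathcal B$ as follows. For each selected good disc, include $B=B(x,10r)$ and put $t_B=\|B\|$. For each bad point, include $B=B(x,\varepsilon)$ and put $t_B=S(B)$.

The discs $\frac12B$ cover $X$, and $\pi^{-1}(\frac12B)$ is covered by $N(B)$ sets of diameter at most $t_B$. The family $\mathcal B$ and the numbers $t_B$ depend only on $h$, and $\mathbb E[N(B)\mid h]\le C$. By (16), disjointness and (17),
$$\mathbb E\sum_{B\in\mathcal B}N(B)(\log L)^\vartheta t_B^q\le C\,\mathbb E\,\nu(\mathbb C)+C(\log L)^\vartheta L^{-c}\le C .$$

By (1), almost surely $\max_Bt_B\to0$ as $L\to\infty$, and $\min_Bt_B\ge2^{-CL^2}$ for large $L$. Hence $\phi(t_B)\le C(\log L)^\vartheta t_B^q$ for large $L$. Fatou's lemma proves (13). ∎

### Proof of Corollary 3

In (M), take $q=d_\gamma$, so that $\alpha=\gamma$ and $d=2$. Let $H$ be the measure $\mathcal H^\phi$ of $D_h$. It is a measurable function of $h$, because compact sets can be covered using finite unions of rational discs. It is also locally determined by $h$.

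Since $\phi(at)/\phi(t)\to a^{d_\gamma}$ as $t\to0$, adding a continuous $f$ to $h$ multiplies $H$ by $e^{\gamma f}$. So (F1) gives
$$\mathbb E\,H(z+rA)=r^2\,\mathbb E\,H(A)\qquad\text{for }A\subset\mathbb D\text{ and }B(z,r)\subset\mathbb D .$$
By Theorem 2(b) and (13), a closed square in $v_0$ has positive and finite expected mass. Hence $\mathbb EH$ is a positive finite multiple of Lebesgue measure on $\mathbb D$. That is, $\mathbb EH=c_\gamma\mathbb E\mu_h$ on $\mathbb D$.

We conclude with Shamov's uniqueness argument [Sha]. The measures $H$ and $\mu_h$ transform in the same way under shifts. By Cameron–Martin,
$$\mathbb E\bigl[e^{(h,f)_\nabla}\bigl(H(A)-c_\gamma\mu_h(A)\bigr)\bigr]=0$$
for all $f\in C_c^\infty(\mathbb C)$ and Borel $A\subset\mathbb D$. Here $(\cdot,\cdot)_\nabla$ is the Dirichlet inner product.

By uniqueness of Laplace transforms, $H(A)-c_\gamma\mu_h(A)$ has conditional mean zero given any finite collection of the variables $(h,f)_\nabla$. By martingale convergence, it vanishes almost surely. Thus $H=c_\gamma\mu_h$ on $\mathbb D$.

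Scaling extends the identity to $\mathbb C$. The shift rule extends it to the cone, since neither measure charges $0$. ∎

## 7. Proof of Theorem 4(b)

Let $\eta_0$ be the curve parametrized by Lebesgue area, and condition on it. For an interval $I$, write $r_I=\operatorname{diam}\eta_0(I)$. We use two almost sure properties.

* The curve $\eta_0$ is locally Hölder continuous with every exponent below $1/2$ [GHM, Corollary 3.5].
* For almost every $t$, $\limsup_{u\downarrow0}r_{[t,t+u]}^2/u=\infty$. This follows from the law of the iterated logarithm of Holden and Yuan [HY, Theorem 1.3].

For measures on the time axis, put
$$\mathcal E(\omega,\omega')=\iint|\eta_0(s)-\eta_0(t)|^{-d}\,\omega(ds)\,\omega'(dt),\qquad\mathcal E(\omega)=\mathcal E(\omega,\omega).$$

*Step 1: a measure on each interval.* Every compact interval $I$ of positive length carries an absolutely continuous probability measure $\omega_I$ with
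$$\sup_z\int|z-\eta_0(t)|^{-d}\,\omega_I(dt)\le Cr_I^{-d}. \tag{18}$$
To construct it, choose $t_1,\dots,t_k\in I$ with $|\eta_0(t_i)-\eta_0(t_j)|\ge r_I|i-j|/k$. Fix $a\in(2,2/d)$. Around each $t_i$, take a subinterval of $I$ of length $k^{-a}$. Its image has area $k^{-a}$ and diameter $o(1/k)$.

Let $\omega_I$ be uniform on the union of these subintervals. Since $d<1$, the left side of (18) is at most $Cr_I^{-d}+Ck^{ad/2-1}$ for large $k$. This proves (18).

By (18), $\mathcal E(\omega_I,\omega_{I'})\le C|\eta_0(t)-\eta_0(t')|^{-d}$ whenever $t\in I$ and $t'\in I'$.

*Step 2: thinning.* Let $E$ be a finite union of compact intervals, carrying an absolutely continuous probability measure $\omega$ of finite energy. Fix $\theta,\delta>0$. For almost every $t\in E$, choose measurably an interval $I_t=[t,t+u]\subset E$ with $u\le u_0$ and $|I_t|\le\delta r_{I_t}^2$.

Take a Poisson process $\Pi$ with intensity $\omega(dt)/(\theta r_{I_t}^d)$, restricted to $\{r_{I_t}\ge r_0\}$. Put
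$$\omega'=\sum_{t\in\Pi}\theta r_{I_t}^d\,\omega_{I_t}.$$
Let $r_0\to0$ and then $u_0\to0$. The mass of $\omega'$ tends to $1$ in $L^2$. By Step 1 and dominated convergence,
$$\mathbb E\,\mathcal E(\omega')\le\mathcal E(\omega)+C\theta+o(1).$$

Choose a suitable realization and normalize it. We obtain finitely many intervals $I\subset E$ with $|I|\le\delta r_I^2$ and $\sum_Ir_I^d\le2/\theta$. Their union carries an absolutely continuous probability measure of energy at most $\mathcal E(\omega)+C'\theta$.

*Step 3: iteration.* Start with a compact interval $E_0$ whose image lies in $v_0\setminus\{0\}$. At stage $j$, apply Step 2 with $\theta=2^{-j}$ and $\delta^q=4^{-j}$. This gives decreasing compact sets $E_j$. By measurable selection, they can be chosen as functions of $\eta_0$.

Put $X=\eta_0(\bigcap_jE_j)$. The energies stay bounded, so a weak limit of the measures shows that $\operatorname{Cap}_{d,0}(X)>0$.

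For each interval $I$ of stage $j$, (F1) and Jensen's inequality give
$$\mathbb E\bigl[\mu_h(\eta_0(I))^q\bigm|\eta_0\bigr]\le C\bigl(|I|/r_I^2\bigr)^qr_I^d .$$
The sum over stage $j$ is at most $C2^{-j}$. Let $\widehat X$ be the image of $\bigcap_jE_j$ under the change to quantum time. Then $\widehat X$ is a compact lift of $X$, and $\mathcal H^q(\widehat X)=0$ almost surely. ∎
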